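\documentclass[11pt,a4paper]{scrartcl}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\F}{\mathrm{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Beta}{Beta}

\title{Near-Optimal Size Reduction in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Labels: \textit{Lattice Reduction, Size Reduction, Dual Basis, Condition Number}

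\begin{abstract}
\noindent
Size reduction shortens a lattice basis without changing its Gram--Schmidt
vectors. The classical procedure can leave the dual basis exponentially long.
Seysen's procedure of 1993 controls both bases, up to a factor
\(n^{O(\log n)}\) in rank \(n\). We determine the true loss up to a logarithm.
For every real unitriangular matrix \(U\) there is an integer unitriangular
matrix \(N\) such that \(UN\) and its inverse both have operator norm
\(O(n)\). For rational input, \(N\) can be computed in deterministic
polynomial time. Conversely, for a random \(U\), no choice of \(N\) brings both
norms below a constant multiple of \(n/\log n\). The algorithm rounds in the
graph lattice of the partially reduced matrix, towards a target that keeps the
graph almost invariant under a fixed reflection. It turns any basis with
Gram--Schmidt decay \(\eta\) into one with the same Gram--Schmidt vectors and
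Seysen condition number \(O(n^2\eta)\). The exponent \(2\) is optimal among
all size reductions.
\end{abstract}

\section{Motivation}

Let \(U\) be a real upper triangular \(n\times n\) matrix with unit diagonal.
Our task is to find an integer matrix \(N\) of the same shape for which
\begin{equation}\label{eq:task}
  \max\big\{\|V\|,\ \|V^{-1}\|\big\},\qquad V=UN,
\end{equation}
is small.

This is the size reduction step of lattice basis reduction. The matrix \(U\)
holds the Gram--Schmidt coefficients of a basis. The norm of \(V\) controls
the lengths of the reduced basis vectors, and the norm of \(V^{-1}\) controls
those of the dual basis. Both are needed when a lattice is compared with an
orthogonal one, as in the lattice distortion problem \cite{BDS16}. They also
govern the working precision of floating-point reduction algorithms
\cite{EKF19} and the accuracy of decoding by rounding \cite{Bab86}.

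The classical procedure, used in the LLL algorithm \cite{LLL82}, brings every
off-diagonal entry of \(V\) into \([-\frac12,\frac12]\). This gives
\(\|V\|\le n\), but no useful control of the inverse. If all these entries
equal \(-\frac12\), the corner entry of \(V^{-1}\) is
\(\frac12(\frac32)^{n-2}\).

H\aa stad and Lagarias \cite{HL90} studied the simultaneous reduction of a
basis and its dual, with a loss of \(\exp(O(n^{1/3}))\). Seysen \cite{Sey93}
lowered the loss to \(n^{O(\log n)}\) by divide and conquer. Having reduced
two diagonal blocks to \(V_1\) and \(V_2\), he chooses a matrix \(F\) with
entries in \([-\frac12,\frac12]\) and sets
\[
  V=\begin{pmatrix}V_1&V_1F\\0&V_2\end{pmatrix},\qquad
  V^{-1}=\begin{pmatrix}V_1^{-1}&-FV_2^{-1}\\0&V_2^{-1}\end{pmatrix}.
\]
Each of the \(\log_2 n\) levels costs a polynomial factor. This is still the
bound used in \cite{BDS16,EKF19}. We know of no published result deciding
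whether the best possible value of \eqref{eq:task} grows polynomially.

\subsection*{Our Contributions}

We show that it does, and we find the exponent.

We begin with a method. Shortening one column of \(V\) together with the
corresponding column of \(V^{-1}\) is a single rounding problem in the graph
lattice \(\{(Vz,z)\}\) of the columns already chosen. The rounding target is
placed far from the origin, in a direction that keeps all Gram--Schmidt
lengths of this lattice of order \(\sqrt n\).

The resulting algorithm is deterministic, runs in polynomial time, and bounds
\eqref{eq:task} by \(O(n)\). The inverse therefore obeys the same bound, up to
a constant, that classical size reduction guarantees for \(V\) alone.

Finally, a volume estimate shows that no size reduction, efficient or not, can
improve on this by more than a factor \(O(\log n)\). The worst-case bounds
compare as follows.
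\begin{center}
\begin{tabular}{lcc}
\toprule
 & \(\|V\|\) & \(\|V^{-1}\|\)\\
\midrule
Classical \cite{LLL82} & \(O(n)\) & \(2^{O(n)}\)\\
Seysen \cite{Sey93} & \(n^{O(\log n)}\) & \(n^{O(\log n)}\)\\
Theorem~\ref{thm:upper} & \(O(n)\) & \(O(n)\)\\
\midrule
Theorem~\ref{thm:lower} & \multicolumn{2}{c}{the larger norm is \(\Omega(n/\log n)\)}\\
\bottomrule
\end{tabular}
\end{center}

Section~\ref{sec:prelim} collects the definitions. Section~\ref{sec:graph}
describes the algorithm and states the results, which are proved in
Section~\ref{sec:proofs}. Two known auxiliary results are reproved in
Appendix~\ref{app:aux}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The groups of real and of integer upper triangular \(n\times n\) matrices with
unit diagonal are \(\NN_n(\R)\) and \(\NN_n(\Z)\). Volumes in \(\NN_n(\R)\)
refer to Lebesgue measure on the entries above the diagonal. The symbol
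\(\|\cdot\|\) denotes the Euclidean norm of a vector and the operator norm of
a matrix. The Frobenius norm is \(\|\cdot\|_\F\), and
\(\kappa(A)=\|A\|\,\|A^{-1}\|\). Logarithms are natural unless a base is
shown. The relations \(\lesssim\) and \(\gtrsim\) hide absolute constants.

For an interval \(\mathcal I\) of indices, \(A_{\mathcal I}\) is the principal
submatrix of \(A\) on \(\mathcal I\). For upper triangular matrices,
\begin{equation}\label{eq:blocks}
  (AA')_{\mathcal I}=A_{\mathcal I}A'_{\mathcal I}
  \qquad\text{and}\qquad
  (A^{-1})_{\mathcal I}=(A_{\mathcal I})^{-1}.
\end{equation}

\subsection{Bases and Size Reduction}

A lattice basis is an invertible matrix \(B\) with columns \(b_i\). The dual
basis vectors \(b_i^*\) are the rows of \(B^{-1}\). Gram--Schmidt
orthogonalisation gives
\begin{equation}\label{eq:qr}
  B=ODU,\qquad D=\diag(g_1,\dots,g_n),
\end{equation}
with \(O\) orthogonal, all \(g_i>0\), and \(U\in\NN_n(\R)\). If \(B\) is
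rational, then so is \(U\). A \emph{size reduction} replaces \(B\) by \(BN\)
with \(N\in\NN_n(\Z)\). It preserves the lattice, \(O\) and \(D\), and
replaces \(U\) by \(UN\).

\subsection{Measures of Conditioning}

\begin{definition}[Size Reduction Constants]
Let
\[
  \omega(n)=\sup_{U\in\NN_n(\R)}\ \min_{N\in\NN_n(\Z)}
  \max\big\{\|UN\|,\ \|(UN)^{-1}\|\big\}.
\]
Let \(\zeta(n)\) be the same quantity with the largest absolute entry in place
of the operator norm.
\end{definition}

The notation \(\zeta(n)\) is that of \cite{BDS16}. Since
\(\zeta(n)\le\omega(n)\le n\zeta(n)\), Seysen's theorem bounds both constants
by \(n^{O(\log n)}\). For a general basis, the Seysen condition number and the
Gram--Schmidt decay are
\[
  S(B)=\max_i\|b_i\|\,\|b_i^*\|,\qquad
  \eta(B)=\max_{i\le j}\frac{g_i}{g_j}.
\]
For every positive diagonal matrix \(D'\) we have
\(S(B)\le\kappa(BD'^{-1})\).

\section{Size Reduction in the Graph Lattice}\label{sec:graph}

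Put \(r=\lceil100\sqrt n\rceil\). We border the input by an extra index \(0\)
and reduce \(\hat U=\diag(r,U)\) to a matrix \(\hat V=\hat U\hat N\) with
\(\hat N\in\NN_{n+1}(\Z)\). By \eqref{eq:blocks}, the block of \(\hat V\) on
\(\{1,\dots,n\}\) is of the form \(V=UN\), and \(V^{-1}\) is the corresponding
block of \(\hat V^{-1}\).

The columns \(v_0=re_0,v_1,\dots,v_n\) of \(\hat V\) are chosen in order.
Suppose that \(v_0,\dots,v_k\) are known, and let \(\hat V_k\) be the block on
\(\{0,\dots,k\}\). Vectors are padded with zeros where necessary. In
\(\R^{n+1}\oplus\R^{n+1}\), set
\[
  \gamma_j=(v_j,e_j),\qquad
  \Gamma_k=\sum_{j\le k}\Z\gamma_j,\qquad
  \G_k=\sum_{j\le k}\R\gamma_j .
\]
Thus \(\G_k\) is the graph of \(\hat V_k\), and we call \(\Gamma_k\) the
\emph{graph lattice}. Let \(P_k\) be the orthogonal projection onto \(\G_k\)
and \(Q_k=I-P_k\), with \(\G_{-1}=\{0\}\). The Gram--Schmidt vectors of the
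graph lattice and their lengths are
\[
  \tg_j=Q_{j-1}\gamma_j,\qquad \rho_j=\|\tg_j\|.
\]

Write column \(k+1\) of \(\hat U\) as \(u+e_{k+1}\). The admissible choices
for the next column are \(v_{k+1}=v+e_{k+1}\) with
\(v\in u+\hat V_k\Z^{k+1}\). Column \(k+1\) of \(\hat V^{-1}\) is then
\(e_{k+1}-\hat V_k^{-1}v\). Both columns are therefore described by the vector
\begin{equation}\label{eq:coset}
  w_{k+1}=(v,\hat V_k^{-1}v)\ \in\ (u,\hat V_k^{-1}u)+\Gamma_k,
\end{equation}
and every point of this coset is admissible.

Rounding finds a point of the coset near any target in \(\G_k\), provided that
the lengths \(\rho_j\) are small. To see how the choice affects
\(\rho_{k+1}\), introduce the reflection \(J(a,b)=(a,-b)\) and the operator
\[
  T_k=Q_kJP_k,
\]
which measures how far \(\G_k\) is from being \(J\)-invariant. Put
\(f=(e_{k+1},e_{k+1})\). Since \(\gamma_{k+1}=(v,0)+f\) and
\((v,0)=\frac12(w_{k+1}+Jw_{k+1})\), we obtain
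\begin{equation}\label{eq:update}
  \tg_{k+1}=\tfrac12T_kw_{k+1}+f .
\end{equation}

This identity suggests the algorithm. If \(T_k\) is very small on
\(\G_{k-1}\), the rounding errors in those directions have little effect on
\(\tg_{k+1}\). The one direction on which \(T_k\) is larger is \(\tg_k\). We
aim \(w_{k+1}\) at a large multiple of \(\tg_k\), so that the next graph
almost contains \(J\tg_k\), much as in a Lanczos iteration for \(J\). The same
picture then holds one index later. It is quantified by
\begin{equation}\label{eq:state}
  \sigma_k=\|T_k\tg_k\|,\qquad
  \beta_k=\|T_kP_{k-1}\|_\F^2=\sum_{j<k}\frac{\|T_k\tg_j\|^2}{\rho_j^2}.
\end{equation}

The rounding errors must also have small operator norm when assembled into a
matrix. For this we use the barrier potential of Batson, Spielman and
Srivastava \cite{BSS12}. For a symmetric matrix \(A\prec\ell I\), put
\begin{equation}\label{eq:barrier}
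  \Phi_\ell(A)=\tr(\ell I-A)^{-1},\qquad
  M(A,\ell)=\frac{R^2}{\Phi_\ell(A)-\Phi_{\ell+1}(A)}+R,
\end{equation}
where \(R=((\ell+1)I-A)^{-1}\).

\begin{definition}[Graph Reduction]\label{def:alg}
Let \(A_0\) be the zero matrix on the indices \(\{0,\dots,n-1\}\). For
\(k=0,\dots,n-1\), perform the following steps.
\begin{enumerate}
\item Set \(m_k=\lceil2r/\sigma_k\rceil\).
\item Let \(M'\) be the Gram matrix of the \(k+1\) vectors
  \(T_k\tg_0,\dots,T_k\tg_{k-1},0\). Let \(M''\) be the block of
  \(M(A_k,n+k)\) on \(\{0,\dots,k\}\).
\item Use Lemma~\ref{lem:round} to find a point of the coset
  \eqref{eq:coset} of the form
  \begin{equation}\label{eq:choice}
    w_{k+1}=m_k\tg_k+\sum_{j\le k}x_j\tg_j,
  \end{equation}
  with all \(|x_j|<1\) and
  \(x^\top(M'+M'')x\le\frac14\tr(M'+M'')\).
\item Take the column \(v_{k+1}\) determined by \(w_{k+1}\), and set
  \(A_{k+1}=A_k+xx^\top\).
\end{enumerate}
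Return \(N=U^{-1}V\).
\end{definition}

\subsection{A Conditioning Guarantee for Graph Reduction}

Our main result holds for every input matrix.

\begin{theorem}\label{thm:upper}
For every \(U\in\NN_n(\R)\), graph reduction is well defined and returns
\(N\in\NN_n(\Z)\) with
\[
  \max\big\{\|UN\|,\ \|(UN)^{-1}\|\big\}\le2\cdot10^4\,n .
\]
For rational \(U\), it runs in deterministic time polynomial in the input
length.
\end{theorem}

A random input shows that little room for improvement remains.

\begin{theorem}\label{thm:lower}
There are absolute constants \(c>0\) and \(n_0\) with the following property.
Let \(n\ge n_0\), and let the entries of \(U\in\NN_n(\R)\) above the diagonal
be independent and uniform on \([0,1)\). With probability at least
\(1-e^{-n}\), every \(V\in U\NN_n(\Z)\) satisfies
\[
  \|V\|_\F\,\|V^{-1}\|_\F\ge\frac{cn^3}{\log^2n}
  \qquad\text{and}\qquad
  S(V)\ge\frac{cn^2}{\log^4n}.
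\]
\end{theorem}

Since \(\|V\|_\F\le\sqrt n\,\|V\|\), the two theorems give
\[
  \frac{n}{\log n}\ \lesssim\ \omega(n)\ \lesssim\ n\qquad(n\ge2).
\]
The guarantee passes to arbitrary bases as follows.

\begin{corollary}\label{cor:basis}
Let \(B\) be a lattice basis, and let \(\bar D\) be the diagonal matrix with
entries \(\bar g_i=\max_{j\le i}g_j\). There is an \(N\in\NN_n(\Z)\),
computable in deterministic polynomial time if \(B\) is rational, such that
\[
  S(BN)\le\kappa(BN\bar D^{-1})\lesssim n^2\,\eta(B).
\]
\end{corollary}

\begin{remark}
The random bases of Theorem~\ref{thm:lower} have \(\eta=1\). The factor
\(n^2\) in Corollary~\ref{cor:basis} is therefore optimal up to
\(O(\log^4n)\). The factor \(\eta(B)\) is unchanged by size reduction, and we
do not study how far other changes of basis can lower it.
\end{remark}

\begin{remark}
For the entrywise constant, our results give
\(\sqrt n/\log n\lesssim\zeta(n)\lesssim n\). This establishes polynomial
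growth but does not determine the exponent in that norm. The lower bound has
the right order, up to the logarithm, for the root mean square of the entries.
Indeed, Theorem~\ref{thm:upper} bounds that mean by \(O(\sqrt n)\) for both
\(V\) and \(V^{-1}\).
\end{remark}

\subsection{Practical Aspects}

The constants were chosen to keep the induction short, and we have not tried
to optimise them or the running time. Seysen's procedure is cheaper per call,
and our improvement is an asymptotic one.

If all \(g_i\) lie within a polynomial factor of each other, then
\eqref{eq:qr} and Theorem~\ref{thm:upper} give
\(\log\kappa(BN)=O(\log n)\). Seysen's bound gives \(O(\log^2n)\). This
logarithm is the usual estimate for the number of bits lost when solving a
linear system with the basis.

Corollary~\ref{cor:basis} also applies to decoding. Put
\(Y=BN\bar D^{-1}\). For a target \(y\), rounding the coordinates of
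\((BN)^{-1}y\) gives the integer vector \(z\) that minimises
\[
  \big\|\bar D\big(z-(BN)^{-1}y\big)\big\|=\big\|Y^{-1}(BNz-y)\big\|.
\]
Hence \(BNz\) solves the closest vector problem within the factor
\(\kappa(Y)\lesssim n^2\eta(B)\). After preprocessing, plain rounding thus
comes within a polynomial factor of the guarantee \(\sqrt n\,\eta(B)\) of the
sequential nearest plane algorithm \cite{Bab86}.

\section{Proofs}\label{sec:proofs}

The upper bound is an induction on the columns. It uses a rounding lemma and
an estimate for a single step. The lower bound compares the volume of the
well-conditioned matrices with that of a fundamental domain.

We start with the rounding. It is Babai's nearest plane procedure \cite{Bab86}
with random choices, as introduced by Klein \cite{Kle00}, made deterministic
by the method of conditional expectations.

\begin{lemma}\label{lem:round}
Let \(y\in\G_k\), and let \(M\) be a positive semidefinite matrix on the
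indices \(\{0,\dots,k\}\). Then \(y+\Gamma_k\) contains a point
\(\sum_{j\le k}x_j\tg_j\) with all \(|x_j|<1\) and
\(x^\top Mx\le\frac14\tr M\).
\end{lemma}

\begin{proof}
Fix the coefficients in the order \(j=k,\dots,0\). Adding an integer multiple
of \(\gamma_j\) shifts the coefficient of \(\tg_j\) by that integer. It leaves
the coefficients of \(\tg_i\) with \(i>j\) unchanged. We can therefore make
\(x_j\) equal to \(\theta\) or to \(\theta-1\), for some \(\theta\in[0,1)\).

Give these two values the probabilities \(1-\theta\) and \(\theta\). The mean
is zero and the second moment is at most \(\frac14\). If \(x'\) holds the
coefficients fixed so far and is zero elsewhere, then
\[
  \mathbb E\,(x'+x_je_j)^\top M(x'+x_je_j)\le x'^\top Mx'+\tfrac14M_{jj}.
\]
Choose a value of positive probability that satisfies this inequality. Summing
over \(j\) proves the claim.
\end{proof}

Step 3 of Definition~\ref{def:alg} applies the lemma with
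\(y=(u,\hat V_k^{-1}u)-m_k\tg_k\).

\subsection{Properties of the Graph Lattice}

The next lemma describes how the quantities \eqref{eq:state} evolve. Note that
\(T_{-1}=0\), and that for \(k\ge0\)
\begin{equation}\label{eq:frob}
  \|T_k\|_\F^2=\beta_k+\sigma_k^2/\rho_k^2 .
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that \(w_{k+1}=\mu\tg_k+\xi\), where \(\mu>0\), \(\xi\in\G_{k-1}\) and
\(\|T_k\xi\|\le1\). Then
\begin{align}
  \big|\rho_{k+1}-\tfrac12\mu\sigma_k\big|&\le\tfrac32,\label{eq:rho}\\
  \beta_{k+1}&\le\beta_k+\frac{9}{(\mu\rho_k)^2},\label{eq:beta}\\
  \sqrt2\le\sigma_{k+1}&\le3+\tfrac12\,\mu\rho_k\sqrt{\beta_k}\,\|T_{k-1}\|_\F .
  \label{eq:sigma}
\end{align}
\end{lemma}

\begin{proof}
Let \(\mathcal H\) be the space of pairs of vectors supported on
\(\{0,\dots,k\}\). It is \(J\)-invariant and contains \(\G_k\), so it contains
the range of \(T_k\). The vectors \(f\) and \(Jf\) have length \(\sqrt2\).
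They are orthogonal to \(\mathcal H\) and to each other. By \eqref{eq:update},
\begin{equation}\label{eq:split}
  \tg_{k+1}=\tfrac\mu2\,T_k\tg_k+y,\qquad
  y=\tfrac12T_k\xi+f,\qquad
  \|y\|^2\le\tfrac14+2=\tfrac94 .
\end{equation}
This proves \eqref{eq:rho}.

Since \(Q_{k+1}=Q_{k+1}Q_k\), we have \(T_{k+1}z=Q_{k+1}T_kz\) for all
\(z\in\G_k\). The terms of \(\beta_{k+1}\) with \(j<k\) therefore sum to at
most \(\beta_k\). For the remaining term, apply \(Q_{k+1}\) to
\eqref{eq:split}. The left side vanishes, so
\[
  \|T_{k+1}\tg_k\|=\frac2\mu\,\|Q_{k+1}y\|\le\frac3\mu .
\]
Dividing by \(\rho_k\) and squaring proves \eqref{eq:beta}.

The vector \(Jf\) is orthogonal to \(\G_{k+1}\subset\mathcal H+\R f\). Hence
\[
  \langle T_{k+1}\tg_{k+1},Jf\rangle
  =\langle J\tg_{k+1},Jf\rangle
  =\langle\tg_{k+1},f\rangle=2,
\]
which gives \(\sigma_{k+1}\ge\sqrt2\).

For the upper bound, put
\[
  a=\langle J\tg_k,\tg_k\rangle/\rho_k^2\in[-1,1],\qquad
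  p=P_{k-1}J\tg_k\in\G_{k-1}.
\]
Then \(P_kJ\tg_k=a\tg_k+p\), so that \(T_k\tg_k=(J-aI)\tg_k-p\). Because
\(J^2=I\),
\begin{equation}\label{eq:lanczos}
  Q_k(J+aI)\,T_k\tg_k
  =Q_k\big((1-a^2)\tg_k-Jp-ap\big)=-T_kp .
\end{equation}
Moreover, \(T_{k+1}\tg_{k+1}=Q_{k+1}(J+aI)\tg_{k+1}\), since \(Q_{k+1}\)
annihilates \(\tg_{k+1}\). Insert \eqref{eq:split} and use
\eqref{eq:lanczos}. As \(\|J+aI\|\le2\), this yields
\[
  \sigma_{k+1}\le\tfrac\mu2\,\|T_kp\|+2\|y\|
  \le\tfrac\mu2\sqrt{\beta_k}\,\|p\|+3 .
\]
Finally, \(p=P_{k-1}JQ_{k-1}\tg_k=T_{k-1}^\top\tg_k\), so
\(\|p\|\le\rho_k\|T_{k-1}\|_\F\). This proves \eqref{eq:sigma}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

We claim that, for \(0\le k\le n\),
\begin{equation}\label{eq:invariant}
  0.9r\le\rho_k\le1.1r,\qquad
  \sqrt2\le\sigma_k\le4,\qquad
  \beta_k\le\frac{50k}{r^4},
\end{equation}
and
\begin{equation}\label{eq:barrierinv}
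  A_k\prec(n+k)I,\qquad\Phi_{n+k}(A_k)\le1 .
\end{equation}
These bounds ensure in particular that every step of
Definition~\ref{def:alg} is well defined. Throughout we use \(r\ge100\) and
\(r^2\ge10^4n\).

For \(k=0\) we have \(\gamma_0=(re_0,e_0)\), so
\[
  \rho_0=\sqrt{r^2+1},\qquad
  \sigma_0=\frac{2r}{\sqrt{r^2+1}},\qquad
  \beta_0=0,\qquad \Phi_n(A_0)=1 .
\]
The claim holds in this case.

Suppose that it holds up to some \(k<n\). Then \(\beta_j\le1/(200r^2)\) for
all \(j\le k\), and therefore
\[
  \tr M'=\sum_{j<k}\|T_k\tg_j\|^2\le1.21\,r^2\beta_k\le\frac1{100}.
\]
Lemma~\ref{lem:barrier} gives \(\tr M''\le2\). Both matrices are positive
semidefinite, so the vector \(x\) of \eqref{eq:choice} satisfies
\[
  x^\top M'x\le1\qquad\text{and}\qquad x^\top M''x\le1 .
\]
By Lemma~\ref{lem:barrier}, the second inequality gives
\eqref{eq:barrierinv} at \(k+1\). The first says that
Lemma~\ref{lem:step} applies with
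\[
  \mu=m_k+x_k,\qquad\xi=\sum_{j<k}x_j\tg_j .
\]

We have \(2r/\sigma_k-1<\mu<2r/\sigma_k+2\). Together with
\eqref{eq:invariant}, this implies \(0.49r\le\mu\le1.44r\), and hence
\[
  r-2\le\tfrac12\mu\sigma_k\le r+4,\qquad
  0.44\,r^2\le\mu\rho_k\le1.6\,r^2 .
\]
Now \eqref{eq:rho} gives \(|\rho_{k+1}-r|\le5.5\le0.1r\). From \eqref{eq:beta},
\[
  \beta_{k+1}\le\beta_k+\frac{9}{0.44^2\,r^4}\le\frac{50(k+1)}{r^4}.
\]
By \eqref{eq:frob},
\(\|T_{k-1}\|_\F^2\le(1/200+16/0.81)/r^2\le20/r^2\). Thus \eqref{eq:sigma} gives
\[
  \sqrt2\le\sigma_{k+1}
  \le3+0.8\,r^2\cdot\frac{1}{\sqrt{200}\,r}\cdot\frac{\sqrt{20}}{r}<4 .
\]
This completes the induction.

Let \(W\) be the matrix with columns \(w_1,\dots,w_n\), and let \(G\) have
columns \(\tg_0,\dots,\tg_{n-1}\). Let \(X\) be the \(n\times n\) matrix whose
columns are the successive vectors \(x\). By \eqref{eq:choice},
\[
  W=G\,\big(\diag(m_0,\dots,m_{n-1})+X\big).
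\]
The columns of \(G\) are orthogonal, so \(\|G\|\le1.1r\). Also
\(m_k\le\sqrt2\,r+1\le1.43r\). Since \(XX^\top=A_n\prec2nI\), we have
\(\|X\|\le\sqrt{2n}\le0.015r\). Using \(r\le101\sqrt n\), we conclude that
\[
  \|W\|\le1.59\,r^2\le17000\,n .
\]
By \eqref{eq:coset}, both \(V-I\) and \(I-V^{-1}\) are submatrices of \(W\).
The norm bound of the theorem follows.

It remains to bound the bit complexity. Let \(q\) be a common denominator of
the entries of \(U\). Every column \(v_k\) lies in \(q^{-1}\Z^{n+1}\) and has
norm \(O(n)\), so its bit length is polynomial, uniformly in \(k\). The
following objects are obtained from \(U\) and \(v_0,\dots,v_k\) by rational
linear algebra: the vectors \(\tg_j\), the operator \(T_k\), the number
\(\sigma_k^2\), the coset \eqref{eq:coset}, and the coordinates of the earlier
\(w_j\) in \eqref{eq:choice}. They and the matrices \(A_k\), \(M'\), \(M''\)
therefore have polynomial bit length. The integer \(m_k\) is the least \(m\ge1\)
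with \(m^2\sigma_k^2\ge4r^2\).

In Lemma~\ref{lem:round}, each step adds an integer multiple of some
\(\gamma_j\), so denominators do not grow. If the current vector has norm
\(L\), the multiple is at most \(L/\rho_j+1\) in absolute value. Thus \(L+1\)
grows by at most a polynomial factor in each of at most \(n\) steps. All
numbers have polynomial length, and the algorithm runs in polynomial time.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:basis}]
Apply Theorem~\ref{thm:upper} to the matrix \(U\) of \eqref{eq:qr}, and put
\(V=UN\). Then
\[
  BN\bar D^{-1}=O\,(D\bar D^{-1})\,(\bar DV\bar D^{-1}),
  \qquad\kappa(D\bar D^{-1})\le\eta(B).
\]
The numbers \(a_j=\log\bar g_j\) are non-decreasing. For any upper triangular
\(Z\), the \((j,l)\) entry of \(\bar DZ\bar D^{-1}\) is therefore
\(Z_{jl}\,e^{-|a_j-a_l|}\). The Fourier transform of the Cauchy density gives
\[
  \bar DZ\bar D^{-1}
  =\int_\R\bar D^{\mathrm it}Z\bar D^{-\mathrm it}\,\frac{\mathrm dt}{\pi(1+t^2)} .
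\]
The matrices \(\bar D^{\mathrm it}\) are unitary, so
\(\|\bar DZ\bar D^{-1}\|\le\|Z\|\). Taking \(Z=V\) and \(Z=V^{-1}\) shows that
\(\kappa(BN\bar D^{-1})\le\eta(B)\,\kappa(V)\).
\end{proof}

\subsection{Bounding the Volume of Well-Conditioned Matrices}

For an \(m\times m\) matrix \(Y\), let \(\Delta_j(Y)\) be the
\(j\)-dimensional volume spanned by its first \(j\) rows, and put
\(\Delta(Y)=\prod_{j=1}^{m-1}\Delta_j(Y)\).

\begin{lemma}\label{lem:minors}
Let \(m\) be even. If \(\det Y=1\) and \(\|Y\|_\F\|Y^{-1}\|_\F\le ms\), then
\(\Delta(Y)\le e^{m^2/2}s^{m^2/8}\).
\end{lemma}

\begin{proof}
Write \(\|Y\|_\F=a\sqrt m\) and \(\|Y^{-1}\|_\F=b\sqrt m\), so that
\(ab\le s\). The volume \(\Delta_j(Y)\) is at most the product of the \(j\)
largest singular values of \(Y\). This equals the product of the \(m-j\)
largest singular values of \(Y^{-1}\). The inequality of arithmetic and
geometric means, together with \((m/j)^j\le e^m\), gives
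\[
  \Delta_j(Y)\le e^{m/2}\min\{a^j,\,b^{m-j}\}.
\]
Use the first bound for \(j<m/2\), the second for \(j>m/2\), and their
geometric mean for \(j=m/2\). In the product, both \(a\) and \(b\) have
exponent \(m^2/8\).
\end{proof}

To treat the Seysen condition number, we must allow the columns to be
rescaled. For \(d\in(0,\infty)^m\) and \(D=\diag(d)\), put
\[
  \mathcal W(d,s)=\big\{V\in\NN_m(\R):
     \|VD^{-1}\|_\F\,\|DV^{-1}\|_\F\le ms\big\},
  \qquad
  \Theta(d)=\prod_{i<j}\frac{d_j}{d_i}.
\]

\begin{lemma}\label{lem:volume}
There is an absolute constant \(C_0\ge1\) with the following property. Let
\(m\ge4\) be even and \(0<s\le m^3\). If \(U\in\NN_m(\R)\) is random as in
Theorem~\ref{thm:lower}, then
\[
  \Pr\big(U\NN_m(\Z)\cap\mathcal W(d,s)\ne\emptyset\big)
  \le\max\{1,\Theta(d)\}\left(\frac{C_0\sqrt s\,\log m}{m}\right)^{m^2/4}.
\]
\end{lemma}

\begin{proof}
The unit cube is a fundamental domain for the right action of \(\NN_m(\Z)\),
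by classical size reduction. This action preserves volume. The probability is
therefore at most \(\vol\mathcal W(d,s)\).

Multiplying \(d\) by a scalar changes neither \(\mathcal W(d,s)\) nor
\(\Theta=\Theta(d)\), so assume that \(\prod_id_i=1\). Substitute
\(V'=DVD^{-1}\in\NN_m(\R)\), which gives \(\mathrm dV=\Theta\,\mathrm dV'\).
With \(Y=VD^{-1}\), we have \(\Delta_j(V')=d_1\cdots d_j\,\Delta_j(Y)\). Since
\(\Theta=\prod_id_i^{2i-m-1}\), it follows that
\[
  \Delta(V')=\Delta(Y)\prod_id_i^{\,m-i}=\Theta^{-1/2}\Delta(Y).
\]
For \(V\in\mathcal W(d,s)\), Lemma~\ref{lem:minors} bounds this by
\(\Theta^{-1/2}e^{m^2/2}s^{m^2/8}\). Take \(\varepsilon=1/\log m\). Markov's
inequality and Lemma~\ref{lem:integral} give
\begin{align*}
  \vol\mathcal W(d,s)
  &\le\Theta\,\big(\Theta^{-1/2}e^{m^2/2}s^{m^2/8}\big)^{1+\varepsilon}
     \int_{\NN_m(\R)}\Delta(V')^{-1-\varepsilon}\,\mathrm dV'\\
  &\le\Theta^{(1-\varepsilon)/2}\,(eC_1)^{m^2}
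     \left(\frac{s^{(1+\varepsilon)/2}}{\varepsilon m}\right)^{m^2/4}.
\end{align*}
Here \(s^{\varepsilon/2}\le e^{3/2}\) and
\(\Theta^{(1-\varepsilon)/2}\le\max\{1,\Theta\}\), which proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let \(n\) be sufficiently large. For every interval \(\mathcal I\), the block
\(U_{\mathcal I}\) is uniform on its own unit cube. By \eqref{eq:blocks},
\(V\in U\NN_n(\Z)\) implies \(V_{\mathcal I}\in U_{\mathcal I}\NN_{|\mathcal I|}(\Z)\).

For the first bound, let \(m\in\{n-1,n\}\) be even and
\(\mathcal I=\{1,\dots,m\}\). Apply Lemma~\ref{lem:volume} with all \(d_i=1\)
and \(\sqrt s=e^{-4}m/(C_0\log m)\). Outside an event of probability at most
\(e^{-m^2}\), every \(V\in U\NN_n(\Z)\) satisfies
\[
  \|V\|_\F\|V^{-1}\|_\F
  \ge\|V_{\mathcal I}\|_\F\|V_{\mathcal I}^{-1}\|_\F
  >ms\gtrsim\frac{n^3}{\log^2n}.
\]

For the second bound, let \(m\) be the largest even integer not exceeding
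\(n/\log n\). Put \(s=cn^2/\log^4n\) with \(c\le1\). Suppose that some
\(V\in U\NN_n(\Z)\) has \(S(V)\le s\). Its columns \(b_i\) and dual vectors
\(b_i^*\) have length at least one, because each has an entry equal to one.
Let \(d_i\) be the power of two with \(d_i/2<\|b_i\|\le d_i\). Then
\[
  1\le d_i\le2n^2\qquad\text{and}\qquad d_i\|b_i^*\|\le2s .
\]
Hence \(V_{\mathcal I}\in\mathcal W(d_{\mathcal I},2s)\) for every interval
\(\mathcal I\) of length \(m\).

We next find such an interval on which \(\Theta\) is small. Write
\(\mathcal I_a=\{a+1,\dots,a+m\}\) and
\(L_i=\sum_{a=0}^{n-m}\log d_{a+i}\). Then
\(|L_i-L_1|\le m\log(2n^2)\) for \(1\le i\le m\). The coefficients
\(2i-m-1\) sum to zero, so
\[
  \sum_{a=0}^{n-m}\log\Theta(d_{\mathcal I_a})
  =\sum_{i=1}^m(2i-m-1)(L_i-L_1)\le m^3\log(2n^2).
\]
There are at least \(n/2\) intervals, and \(m\le n/\log n\). One of them
therefore satisfies \(\Theta(d_{\mathcal I})\le e^{6m^2}\).

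The number of possible pairs \((\mathcal I,d_{\mathcal I})\) is at most
\(n(2+2\log_2n)^m\le e^{m^2}\), and \(2s\le m^3\). By Lemma~\ref{lem:volume}
and a union bound, such a \(V\) exists with probability at most
\[
  e^{7m^2}\left(\frac{C_0\sqrt{2s}\,\log m}{m}\right)^{m^2/4}
  \le e^{7m^2}\big(2C_0\sqrt{2c}\big)^{m^2/4},
\]
where we used \(m\ge n/(2\log n)\). For a sufficiently small absolute constant
\(c\), this is at most \(e^{-m^2}\). The two exceptional probabilities sum to
at most \(e^{-n}\).
\qed

\appendix
\section{Technical Auxiliary Results}\label{app:aux}

The first result is the upper barrier step of \cite{BSS12}, in the notation of
\eqref{eq:barrier}.

\begin{lemma}\label{lem:barrier}
Let \(A\) be symmetric with \(A\prec\ell I\). Then \(M(A,\ell)\) is positive
definite and \(\tr M(A,\ell)\le1+\Phi_\ell(A)\). If
\(x^\top M(A,\ell)\,x\le1\), then
\[
  A+xx^\top\prec(\ell+1)I\qquad\text{and}\qquad
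  \Phi_{\ell+1}(A+xx^\top)\le\Phi_\ell(A).
\]
\end{lemma}

\begin{proof}
In terms of the eigenvalues \(\lambda_i\) of \(A\),
\[
  \delta:=\Phi_\ell(A)-\Phi_{\ell+1}(A)
  =\sum_i\frac1{(\ell-\lambda_i)(\ell+1-\lambda_i)}\ge\tr R^2>0 .
\]
Together with \(\tr R\le\Phi_\ell(A)\), this proves the first assertion. For
the second, we may assume that \(x\ne0\). The hypothesis reads
\(x^\top R^2x\le\delta\,(1-x^\top Rx)\). It forces \(x^\top Rx<1\), which is
equivalent to \(A+xx^\top\prec(\ell+1)I\). The Sherman--Morrison formula then
gives
\[
  \Phi_{\ell+1}(A+xx^\top)
  =\Phi_{\ell+1}(A)+\frac{x^\top R^2x}{1-x^\top Rx}
  \le\Phi_{\ell+1}(A)+\delta=\Phi_\ell(A).\qedhere
\]
\end{proof}

The second is a case of the Gindikin--Karpelevich formula \cite{GK62}. We
derive it because its normalisation in growing dimension matters here.

\begin{lemma}\label{lem:integral}
For every \(\varepsilon>0\),
\[
  \int_{\NN_m(\R)}\Delta(V)^{-1-\varepsilon}\,\mathrm dV
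  =\prod_{l=1}^{m-1}\Beta\big(\tfrac12,\tfrac{l\varepsilon}{2}\big)^{m-l}.
\]
If \(1/m\le\varepsilon\le1\), this is at most
\(C_1^{m^2}(\varepsilon m)^{-m^2/4}\) for an absolute constant \(C_1\).
\end{lemma}

\begin{proof}
Let \(V'\in\NN_{m-1}(\R)\) be the leading block of \(V\), and let
\(v\in\R^{m-1}\) be the part of the last column above the diagonal. Write
\(V'V'^\top=LL^\top\) with \(L\) lower triangular and of positive diagonal.
Then \(\det L=1\), so the substitution \(y=L^{-1}v\) preserves volume. The
matrix determinant lemma gives
\[
  \Delta_j(V)^2=\Delta_j(V')^2\,(1+y_1^2+\dots+y_j^2),\qquad j\le m-1,
\]
and \(\Delta_{m-1}(V')=1\). The integral in dimension \(m\) is thus the
integral in dimension \(m-1\) multiplied by
\[
  \int_{\R^{m-1}}\prod_{j=1}^{m-1}
    (1+y_1^2+\dots+y_j^2)^{-(1+\varepsilon)/2}\,\mathrm dy
  =\prod_{l=1}^{m-1}\Beta\big(\tfrac12,\tfrac{l\varepsilon}{2}\big).
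\]
To evaluate this factor, integrate over \(y_{m-1},\dots,y_1\) in turn, using
\[
  \int_\R(a+y^2)^{-(1+t)/2}\,\mathrm dy=a^{-t/2}\Beta(\tfrac12,\tfrac t2)
\]
with \(t=\varepsilon,2\varepsilon,\dots,(m-1)\varepsilon\). The formula follows
by induction on \(m\).

Log-convexity of the Gamma function gives
\(\Beta(\frac12,t)\le\sqrt{\pi(t+1/2)}\,/\,t\) for \(t>0\). For \(l<m\) and
\(\varepsilon m\ge1\), it follows that
\[
  \Beta\big(\tfrac12,\tfrac{l\varepsilon}{2}\big)
  \le2\sqrt\pi\,(\varepsilon m)^{-1/2}\,\frac ml .
\]
Moreover, \(\prod_{l<m}(m/l)^{m-l}\le(m^m/m!)^m\le e^{m^2}\). The integral is
therefore at most \((2e\sqrt\pi)^{m^2}(\varepsilon m)^{-m(m-1)/4}\). Since
\((\varepsilon m)^{m/4}\le e^{m^2/4}\), the stated bound follows.
\end{proof}

\end{document}
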